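\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Quasi-morphisms on contactomorphism groups\\ and Lagrangian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every Liouville fillable contact structure on a closed manifold of dimension at least five can be changed inside a ball, within its homotopy class, so that the universal cover of the identity component of the contactomorphism group carries any prescribed finite number of linearly independent monotone quasi-morphisms. This applies in particular to spheres. In dimension three we obtain such quasi-morphisms on all sufficiently negative half-integral surgeries on links in fillable manifolds, hence on hyperbolic manifolds. The quasi-morphisms measure the twisting of Lagrangian discs around a Lagrangian sphere in the filling, and they survive subcritical and flexible surgery. In the opposite direction, we prove that the boundary of a product of two Liouville manifolds, such as the standard contact $T^3$, never carries a monotone quasi-morphism, although it is often orderable.
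\end{abstract}

\section{Introduction and results}

Which closed contact manifolds admit a quasi-morphism on the universal cover of their contactomorphism group? The published examples known to us are prequantization bundles, and they are obtained from Givental's nonlinear Maslov index or its variants. Zapolsky \cite{Zap} suggested that the fibers of such a bundle supply a scale which other contact manifolds lack, and asked whether there is a general method of constructing quasi-morphisms.

We give such a method. Its input is a Lagrangian sphere in a Liouville filling, and it uses no assumption on the Reeb flow. It shows that in dimension at least five the topology of a fillable manifold never obstructs quasi-morphisms. We also show that no method can produce monotone quasi-morphisms on all orderable contact manifolds.

\subsection{Basic notions and the results}

All \emph{quasi-morphisms} are homogeneous. Thus a quasi-morphism is a real function $\mu$ on a group which satisfies $\mu(a^k)=k\mu(a)$ for $k\in\Z$ and has finite \emph{defect} $\sup_{a,b}|\mu(ab)-\mu(a)-\mu(b)|$. A group \emph{carries} a quasi-morphism if it has a nonzero one.

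Contact manifolds are closed and cooriented. We write $\Cont_0(V)$ for the identity component of the contactomorphism group of $V$, and $\wt\Cont_0(V)$ for its universal cover. A time-dependent contact Hamiltonian $h$ generates an element $\wt\phi_h\in\wt\Cont_0(V)$. Following \cite{EP00}, we put $g\preceq g'$ if $g^{-1}g'=\wt\phi_h$ with $h\geq0$, and call $V$ \emph{orderable} if $\preceq$ is a partial order.

A quasi-morphism $\mu$ on $\wt\Cont_0(V)$ is \emph{monotone} if it respects $\preceq$, and \emph{continuous} if $h\mapsto\mu(\wt\phi_h)$ is continuous in the $C^0$ topology. It has the \emph{vanishing property} if $\mu(\wt\phi_h)=0$ whenever all the $h_t$ are supported in a set $U$ with $\psi(U)\cap\overline U=\varnothing$ for some $\psi\in\Cont_0(V)$. These notions come from \cite{BZ}, where it is shown that a nonzero monotone quasi-morphism forces $V$ to be orderable.

Our main result is the following.

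\begin{thm}\label{thm:main}
Let $(Y,\xi_0)$ be a connected contact manifold of dimension $2n-1\geq5$ with a Liouville filling $W_0$, and let $r\geq1$. There is a Liouville fillable contact structure $\xi$ on $Y$, equal to $\xi_0$ outside a ball and homotopic to $\xi_0$ as an almost contact structure, such that $\wt\Cont_0(Y,\xi)$ carries linearly independent monotone continuous quasi-morphisms $\mu_1,\dots,\mu_r$.

If $2c_1(W_0)=0$, then the $\mu_i$ have the vanishing property, and their differences descend to $\Cont_0(Y,\xi)$.
\end{thm}

The statement fails in dimension three, since the only tight contact structure on $S^3$ is not orderable \cite{EKP}. There we have the following substitute.

\begin{thm}\label{thm:three}
Let $Y$ be a connected Liouville fillable contact $3$-manifold, and let $k_1\cup\dots\cup k_r\subset Y$ be a framed link. For all sufficiently large integers $N_1,\dots,N_r$, the Dehn surgery on this link with coefficients $\frac12-N_i$ has a Liouville fillable contact structure for which $\wt\Cont_0$ carries $r$ linearly independent monotone continuous quasi-morphisms. If $Y=S^3$ and the $N_i$ have suitable parities, the last assertion of Theorem \ref{thm:main} holds as well.
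\end{thm}

\begin{rem}
\begin{enumerate}
\item If $W_0$ is Weinstein, so is the filling of $\xi$. The almost contact manifolds of dimension at least five with Weinstein fillings are characterized in \cite{BCS}. They include, for instance, all simply connected almost contact $7$-manifolds with torsion-free $\pi_2$.
\item If the link in Theorem \ref{thm:three} is hyperbolic, so are the surgered manifolds for large $N_i$, by Thurston's hyperbolic Dehn surgery theorem.
\item For $r\geq2$ the differences $\mu_i-\mu_j$ show that $\Cont_0$ itself is not uniformly perfect and has a stably unbounded conjugation-invariant norm.
\end{enumerate}
\end{rem}

Next comes the obstruction.

\begin{thm}\label{thm:product}
Let $V$ be the ideal contact boundary of $\wh W_1\times\wh W_2$, where $\wh W_1,\wh W_2$ are the completions of connected Liouville domains of positive dimension. Then every monotone quasi-morphism on $\wt\Cont_0(V)$ is zero.
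\end{thm}

This covers the unit cotangent bundle of every product of two closed connected manifolds of positive dimension. All of these are orderable \cite{CN}. Together, Theorems \ref{thm:main} and \ref{thm:product} exhibit three different behaviors in one homotopy class.

\begin{coroll}\label{cor:spheres}
For even $n\geq4$, the standard homotopy class on $S^{2n-1}$ contains Stein fillable contact structures of each of the following kinds: non-orderable; orderable but carrying no monotone quasi-morphism; carrying a monotone quasi-morphism.
\end{coroll}

We now describe the construction. Let $W$ be a Liouville domain of dimension $2n\geq4$, possibly disconnected, with boundary $V$. Let $S\subset W$ be a Lagrangian sphere, and let $\tau$ be the Dehn twist along $S$. By a \emph{disc} we mean a properly embedded Lagrangian disc in $W$ which is conical near its Legendrian boundary. Floer cohomology is taken over $\Z/2$. Put
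$$\cD=\{\text{discs }K\,|\,\dim HF(S,K)=1\}.$$
For example, a disc meeting $S$ transversely in a single point lies in $\cD$. The group $\wt\Cont_0(V)$ acts on discs, considered up to isotopy fixing the boundary.

If $V$ is connected and $2c_1(W)=0$, we fix a trivialization of the square of the canonical bundle, so that Lagrangians can be graded \cite{Sei00}. Transport along a loop $\gamma\in\pi_1(\Cont_0(V))$ then shifts the grading near $V$ by $[-m(\gamma)]$ for an integer $m(\gamma)$, the \emph{Maslov index} of $\gamma$.

\begin{thm}\label{thm:twist}
Assume $\cD\neq\varnothing$. If $K,L\in\cD$ have disjoint boundaries, the function $k\mapsto\dim HF(\tau^kK,L)$ attains its minimum at a unique integer $d(K,L)$. The formula
$$\mu_S(g)=\lim_{k\to\infty}\frac{d(g^kK,L)}k\,,$$
where $\partial L$ is chosen disjoint from all the $g^k\partial K$, defines a monotone continuous quasi-morphism on $\wt\Cont_0(V)$. It has defect at most $8$ and is independent of $K$ and $L$. Moreover:
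\begin{enumerate}
\item $\mu_S\neq0$ if and only if the product $HW(\tau K,K)\otimes HF(S,\tau K)\to HF(S,K)$ is nonzero, where $HW$ is wrapped Floer cohomology. For $W=D^*S^n$ and the zero section $S$ we have $\mu_S\neq0$.
\item If $\mu_S\neq0$, it remains nonzero after attaching a sufficiently thin Weinstein handle which is subcritical or, when $n\geq3$, is attached along a loose Legendrian sphere.
\item If $\mu_S\neq0$, $V$ is connected and $2c_1(W)=0$, then $\mu_S$ has the vanishing property, and it equals $m/(n-1)$ on $\pi_1(\Cont_0(V))$.
\end{enumerate}
\end{thm}

On a prequantization bundle a nonzero monotone quasi-morphism is positive on the Reeb loop, so it cannot descend to $\Cont_0$. Ours can.

\begin{coroll}\label{cor:descent}
Under the assumptions of item (iii), the connected sum $V\#S^*T^n$ carries a monotone quasi-morphism which descends to $\Cont_0(V\#S^*T^n)$. An example is $\R P^3\#T^3$.
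\end{coroll}

Finally, we record an application to contact rigidity.

\begin{thm}\label{thm:rigidity}
Suppose $V$ is connected and $\mu_S\neq0$, and let $K,L\in\cD$. No contact isotopy displaces $\partial K$ from a closed set which contains $\partial L$ and is invariant under some Reeb flow. Each contact manifold of Theorem \ref{thm:three} contains $r$ disjoint compressible pre-Lagrangian tori, none of which is displaceable.
\end{thm}

\subsection{Discussion}

Beyond Poincar\'e's rotation number, the earlier constructions are the following.
\begin{itemize}
\item Givental's nonlinear Maslov index \cite{Giv} is a quasi-morphism for $\R P^{2n-1}$, see \cite{BenS}.
\item Borman--Zapolsky \cite{BZ} and Zapolsky \cite{Zap} transferred it, by contact reduction, to prequantizations of even toric manifolds and of their products with Grassmannians $\mathrm G_2(\mathbb C^{2n})$.
\item Granja--Karshon--Pabiniak--Sandon \cite{GKPS} treated lens spaces. A Floer-theoretic construction for these was announced by Albers--Shelukhin--Zapolsky, see \cite{Zap}.
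\end{itemize}
Recently Cant--Kilgore--Zhang \cite{CKZ} used equivariant Floer cohomology to define monotone integer-valued analogues of Givental's index for finite quotients of fillable manifolds. On the flexible side, Fraser--Polterovich--Rosen \cite{FPR} and Courte--Massot \cite{CM} proved that the contactomorphism groups of standard spheres and of certain open books are bounded. The orderability of our examples already follows from \cite{CCD}, since their fillings have nonzero symplectic cohomology.

The integer $d(K,L)$ imitates the twisting of two arcs around a curve on a surface. For a boundary-parallel curve this twisting leads to the fractional Dehn twist coefficient, which is a quasi-morphism \cite{Mal}. The growth of Floer ranks under twisting was studied by Keating \cite{Kea} and Hedden--Mark \cite{HM}. Baldwin--Sivek \cite{BS} obtained a quasi-morphism on the knot concordance group from the minimum of a similar rank function. Playing a product off against Poincar\'e duality is the idea of Entov--Polterovich \cite{EP03}. Passing from an almost total order to a quasi-morphism is in the spirit of Ben Simon--Hartnick \cite{BH}. The surgeries we use follow Ding--Geiges \cite{DG} and Eliashberg--Ganatra--Lazarev \cite{EGL}.

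Our results do not classify the contact manifolds which carry quasi-morphisms. The construction needs a filling, and Theorem \ref{thm:product} says nothing about quasi-morphisms that are not monotone. We do not know what happens for unit cotangent bundles of hyperbolic surfaces.

\section{Preliminaries}

Write $G=\wt\Cont_0(V)$, and let $R_t\in G$ be the Reeb flow of a contact form. A quasi-morphism is conjugation invariant and additive on commuting elements. If its defect is $D$, its absolute value on a product of $N$ commutators is at most $2ND$.

If $h\leq h'$, then $\wt\phi_h\preceq\wt\phi_{h'}$. Hence every element of $G$ lies between $R_{-T}$ and $R_T$ for some $T$. For monotone $\mu$ the function $t\mapsto\mu(R_t)$ is linear, and it follows that
\begin{equation}\label{eq:positive}
\mu\text{ monotone and nonzero},\quad h>0\qquad\Longrightarrow\qquad\mu(\wt\phi_h)>0.
\end{equation}

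We identify discs with their cylindrical completions in $\wh W$. Any compact family of cylindrical Lagrangians can be pulled back into $W$ by the Liouville flow. Since $n\geq2$, discs, spheres and their isotopies are automatically exact.

A contact isotopy $\phi_t$ extends to a Hamiltonian isotopy $\Phi_t$ of $\wh W$ which is homogeneous at infinity. For $g=[\phi_t]$ we put $gK=\Phi_1K$. If $K_t$ is any isotopy of discs with $K_0=K$ and $\partial K_t=\phi_t(\partial K)$, then $\Phi_1\Phi_t^{-1}K_t$ joins $gK$ to $K_1$ with fixed boundary. This, and the same argument for homotopies of paths, gives the action of $G$ mentioned above. It commutes with $\tau$. Conversely, every Legendrian isotopy is induced by a contact isotopy supported near its trace.

Call two Lagrangians, each a disc or closed and exact, \emph{separated} if their boundaries are disjoint. We use the following standard properties of Floer cohomology. For (F1) and (F3) see \cite[Section 3]{GPS}, in particular Lemma 3.26 there.

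\begin{itemize}
\item[(F1)] For a separated pair, $HF(K,L)$ is finite-dimensional. It is invariant under isotopies through separated pairs and under exact symplectomorphisms supported in the interior of $W$. For pairwise separated Lagrangians there are associative products $HF(L,M)\otimes HF(K,L)\to HF(K,M)$.
\item[(F2)] $HF(L,K)$ is dual to $HF(K,L)$. The products define a trilinear form on $HF(M,K)\otimes HF(L,M)\otimes HF(K,L)$ which is invariant under cyclic permutations, since the three versions count the same triangles.
\item[(F3)] Let $K_t$ be an isotopy of discs whose boundary moves positively, with $K_0,K_1$ separated. Then there is a continuation element in $HF(K_1,K_0)$, and multiplication by it is an isomorphism $HF(S,K_1)\to HF(S,K_0)$. Also $HW(K,L)=\varinjlim_T HF(R_TK,L)$.
\item[(F4)] Let $W\subset W'$ be a Liouville subdomain. Consider exact Lagrangians in $W'$ which, outside $W$, are pairwise disjoint and tangent to the Liouville vector field. Then the Floer groups of distinct members, and the products between them, may be computed in $W$ \cite[Lemma 7.2]{AS}.
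\end{itemize}

Given pairwise separated discs $K_i$, we can attach a Weinstein handle along each $\partial K_i$. The union of $K_i$ with the core of its handle is a closed exact Lagrangian $\wh K_i$ homeomorphic to a sphere. We call this \emph{capping}. By (F4), it does not change the Floer groups of distinct members or their products. The following theorem, proved for closed Lagrangians, therefore holds for separated discs too.

\begin{thm}[{Seidel \cite[Theorem 1 and the remarks following it]{Sei03}}]\label{thm:seidel}
There is an exact triangle
$$HF(S,L)\otimes HF(K,S)\longrightarrow HF(K,L)\longrightarrow HF(\tau^{-1}K,L)\longrightarrow HF(S,L)\otimes HF(K,S)$$
whose first map is the product. In the graded case, with $\tau$ graded trivially outside its support, we have $\tau S=S[1-n]$, and the three maps have degrees $0,0,1$. \qed
\end{thm}

In the graded case we need one more property. Call an isotopy of discs $K_t$, $t\in[0,1]$, \emph{generic} with respect to $L$ if $K_0$ and $K_1$ are separated from $L$, the trace of $\partial K_t$ is transverse to $\partial L$, and the finitely many crossings occur at distinct times. A small perturbation of $L$ achieves this.

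\begin{itemize}
\item[(F5)] For a generic isotopy of graded discs there is a finite set $\Delta\subset\Z$ such that $HF^j(K_0,L)\cong HF^j(K_1,L)$ for $j\notin\Delta$. The set $\Delta$ depends only on the graded germs of $\partial K_t$ and $\partial L$ at the crossings.
\end{itemize}
Indeed, near a crossing time the isotopy can be replaced by a short piece of the forward or backward Reeb flow, deforming its ends through separated pairs. As in the construction of the wrapped complex \cite{AS}, this adds or removes one generator, which corresponds to the short Reeb chord. The degree of that generator is determined at the crossing.

\section{Proofs}

\subsection{Construction of the twisting number}\label{ss:twisting}

By (F1), the set $\cD$ is preserved by $\tau$ and by all isotopies. For separated $K,L\in\cD$ put $\rk(K,L)=\dim HF(K,L)$. This is symmetric by (F2). Write
$$K\succ L\qquad\text{if the product }HF(K,L)\otimes HF(S,K)\to HF(S,L)\text{ is nonzero}.$$
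Equivalently, some morphism from $K$ to $L$ induces an isomorphism between the lines $HF(S,K)$ and $HF(S,L)$.

\begin{lemma}\label{lem:order}
Let $K,L,M\in\cD$ be pairwise separated.
\begin{enumerate}
\item If $K\succ L$ and $L\succ M$, then $K\succ M$.
\item The relations $K\succ L$ and $L\succ K$ cannot both hold.
\item The difference $\rk(\tau^{-1}K,L)-\rk(K,L)$ is $-1$ if $L\succ K$, and $+1$ otherwise. The difference $\rk(\tau K,L)-\rk(K,L)$ is $-1$ if $K\succ L$, and $+1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is associativity.

For (ii), suppose that $x\in HF(K,L)$ and $y\in HF(L,K)$ both act nontrivially on $HF(S,\cdot)$. Cap $K$ and $L$. The cocore $C$ of the handle attached along $\partial K$ meets $\wh K$ transversely in one point and misses $\wh L$. Cap $C$ as well. The element $yx$ of the ring $HF(\wh K,\wh K)\cong H^*(S^n;\Z/2)$ acts as the identity on $HF(S,\wh K)$. It is therefore not nilpotent, and in this ring that makes it invertible. But its action on $HF(\wh C,\wh K)=\Z/2$ factors through $HF(\wh C,\wh L)=0$, a contradiction.

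For (iii), the first term in Theorem \ref{thm:seidel} is one-dimensional. By (F2), the first map is nonzero exactly when $HF(L,K)\otimes HF(S,L)\to HF(S,K)$ is nonzero, that is, when $L\succ K$. This gives the first assertion. The second follows by exchanging $K$ and $L$, because $\rk(\tau K,L)=\rk(\tau^{-1}L,K)$.
\end{proof}

\begin{prop}\label{prop:d}
For separated $K,L\in\cD$ there is a unique integer $d(K,L)$ such that $\rk(\tau^kK,L)-|k-d(K,L)|$ is independent of $k$. It has the following properties.
\begin{enumerate}
\item It is invariant under isotopies through separated pairs. In particular $d(gK,gL)=d(K,L)$ for $g\in G$.
\item $d(L,K)=-d(K,L)$ and $d(\tau K,L)=d(K,L)-1$.
\item $K\succ L$ if and only if $d(K,L)\geq1$.
\item If $K,L,M$ are pairwise separated, then $|d(K,M)-d(K,L)-d(L,M)|\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f(k)=\rk(\tau^kK,L)$. By Lemma \ref{lem:order}(iii), consecutive values of $f$ differ by $\pm1$. By items (ii) and (iii) of that lemma, applied to $\tau^kK$ and $L$, the function $f$ has no local maximum. Since $f\geq0$, it cannot be monotone on all of $\Z$. So it decreases up to a unique minimum and increases afterwards. This defines $d$.

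Items (i) and (ii) follow from (F1) and the identity $\rk(\tau^kL,K)=\rk(\tau^{-k}K,L)$. Item (iii) holds because $K\succ L$ means $f(1)<f(0)$.

For (iv), put $i=d(K,L)-1$ and $j=d(L,M)-1$. By (ii) and (iii) we have $\tau^{i+j}K\succ\tau^jL\succ M$. Hence $\tau^{i+j}K\succ M$, which says that $d(K,M)\geq d(K,L)+d(L,M)-1$. The same inequality for the triple $M,L,K$ gives the opposite bound.
\end{proof}

\subsection{Constructing the quasi-morphism}\label{ss:qm}

Two Legendrians are generically disjoint, and small perturbations do not change $d$. So when we compare finitely many values of $d$, we may assume that any further pairs that we need are separated. By the Baire theorem, a disc can also be perturbed so as to be separated from countably many given discs.

For $g\in G$ and $K,L\in\cD$, with $L$ separated from $K$ and $gK$, put
$$D_g(K,L)=d(gK,L)-d(K,L).$$
Replacing $L$ by $L'$ changes both terms by $d(L,L')$, up to an error of $1$ each. Replacing $K$ by $K'$ changes both terms by $d(K',K)=d(gK',gK)$, again up to an error of $1$ each. So the maximum $q^+(g)$ and the minimum $q^-(g)$ of $D_g$ exist, and they differ by at most $4$.

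The identity
$$D_{gg'}(K,L)=D_g(g'K,L)+D_{g'}(K,L)$$
shows that $q^+$ is subadditive, $q^-$ is superadditive, and $q^+(g^{-1})=-q^-(g)$. Therefore $\mu_S(g)=\lim_k q^\pm(g^k)/k$ exists and lies between $q^-(g)$ and $q^+(g)$. It is a quasi-morphism of defect at most $8$, and
\begin{equation}\label{eq:estimate}
|\mu_S(g)-D_g(K,L)|\leq4\qquad\text{for all admissible }K,L.
\end{equation}
Applying this to $g^k$ gives the formula of Theorem \ref{thm:twist}. It also shows:
\begin{equation}\label{eq:subheavy}
\text{if $h_t$ vanishes on $\partial K$ for all $t$, where $K\in\cD$, then }\mu_S(\wt\phi_h)=0.
\end{equation}
Indeed, the flow of such an $h$ preserves $\partial K$.

\emph{Monotonicity.} Let $g=\wt\phi_h$ with $h\geq0$, and fix $K,L$. A small perturbation, which does not change $D_g(K,L)$, makes $h$ positive and $gK$ separated from $K$. By (F3) we then have $gK\succ K$. So $D_g(K,L)\geq d(gK,K)-1\geq0$, and thus $\mu_S(g)\geq q^-(g)\geq0$. If $g\preceq g'$, then $g^k\preceq g'^k$ for $k>0$, whence $k\mu_S(g')\geq k\mu_S(g)-8$. Letting $k\to\infty$ proves monotonicity.

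\emph{Continuity.} By monotonicity it is enough to show that $\mu_S(\wt\phi_{h+\epsilon})\to\mu_S(\wt\phi_h)$ as the constant $\epsilon$ tends to $0$. Fix $k$ and a pair $K,L$ which is admissible for $\wt\phi_h^{\,k}$. For small $\epsilon$ the elements $\wt\phi_h^{\,k}$ and $\wt\phi_{h+\epsilon}^{\,k}$ give the same value of $D(K,L)$. By \eqref{eq:estimate}, $|\mu_S(\wt\phi_{h+\epsilon})-\mu_S(\wt\phi_h)|\leq8/k$.

\begin{proof}[Proof of Theorem \ref{thm:twist}(i)]
By (F3), the product in the statement is nonzero if and only if $\tau R_TK\succ K$ for some $T$, that is, if and only if $d(R_TK,K)\geq2$ for some $T$. If this holds, Proposition \ref{prop:d} gives $d(R_T^{k+1}K,L)\geq d(R_T^kK,L)+1$ for all $k$, so $\mu_S(R_T)\geq1$. Conversely, if $\mu_S\neq0$, then $d(R_TK,K)\geq\mu_S(R_T)-5$ for generic $T$, and this tends to infinity by \eqref{eq:positive}.

Now let $W=D^*S^n$. A cotangent fiber $F$ lies in $\cD$. Let $\gamma\in G$ be the loop given by the geodesic flow of the round metric. The twist $\tau$ is the time-$2\pi$ map of $\rho(|p|)$, where $\rho$ vanishes for large arguments and $\rho(-t)=\rho(t)-t$ near $0$, see \cite{Sei03}. The function $|p|-2\rho(|p|)$ is smooth on $T^*S^n$. Its flow is the geodesic flow near the boundary, and its time-$2\pi$ map is $\tau^{-2}$. Hence $\gamma^kF=\tau^{-2k}F$, and
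\begin{equation}\label{eq:geodesic}
\mu_S(\gamma)=2.\qedhere
\end{equation}
\end{proof}

\begin{rem}
The quasi-morphism $\mu_S$ may vanish. Suppose that a closed exact Lagrangian $S'$ meets $S$ transversely in one point. Section \ref{ss:twisting} remains valid with one of the discs replaced by $S'$. But $d(K,S')$ is invariant under all isotopies of $K$, so $\mu_S=0$. This is why the plumbing used below has to be made flexible away from $S$.
\end{rem}

\subsection{Loops and the vanishing property}

In this subsection $V$ is connected, $2c_1(W)=0$, and all discs are graded. Gradings are carried along isotopies by continuity.

Let $b(K,L)$ be the degree of the line $HF^*(S,L)\otimes HF^*(K,S)$. It is invariant under all isotopies, and it satisfies
$$b(K[l],L)=b(K,L)+l,\qquad b(\tau^kK,L)=b(K,L)-k(n-1).$$
For separated $K,L\in\cD$ put
$$e(K,L)=b(K,L)-(n-1)\,d(K,L).$$

\begin{lemma}\label{lem:window}
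Let $K_t\in\cD$ be generic with respect to $L\in\cD$, and let $\Delta$ be as in (F5). If $d(K_0,L)\neq d(K_1,L)$, then $e(K_0,L)\in\Delta\cup(\Delta+n-1)$.
\end{lemma}

\begin{proof}
Write $d_i=d(K_i,L)$. Take $k=d_0$ if $d_1<d_0$, and $k=d_0+1$ otherwise. Put $b=b(\tau^kK_0,L)=b(\tau^kK_1,L)$. Then $b$ equals $e(K_0,L)$ or $e(K_0,L)-(n-1)$.

By Theorem \ref{thm:seidel} for the pair $(\tau^kK_i,L)$, the number
$$\dim HF^b(\tau^kK_i,L)-\dim HF^b(\tau^{k-1}K_i,L)$$
is the rank of the first map of the triangle. This rank is $1$ if $k>d_i$, and $0$ otherwise. By the choice of $k$, it differs for $i=0$ and $i=1$. The isotopies $\tau^kK_t$ and $\tau^{k-1}K_t$ have the same graded boundary as $K_t$, so (F5) gives $b\in\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}(iii)]
Choose $T$ with $\mu_S(R_T)>4$. Choose $K,L\in\cD$ so that the isotopy $R_tK$, $t\in[0,T]$, is generic with respect to $L$. For a loop $\gamma$, the discs $K^j=(\gamma^jK)[jm(\gamma)]$ all have the same graded boundary as $K$. So the isotopies $R_tK^j$ share one set $\Delta$. By \eqref{eq:estimate}, $d(\,\cdot\,,L)$ takes different values at the two ends of each of them. Lemma \ref{lem:window} shows that
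$$e(K^j,L)=b(K,L)+jm(\gamma)-(n-1)\,d(\gamma^jK,L)$$
is bounded in $j$. Dividing by $j$ gives $(n-1)\mu_S(\gamma)=m(\gamma)$.

For the vanishing property, let $g=[\phi_t]$ be generated by a Hamiltonian supported in a set $U$ which is displaced by $\psi\in\Cont_0(V)$. Suppose $\mu_S(g)\neq0$. Passing to a power, we may assume $|\mu_S(g)|>4$. The element $g'=[\psi\phi_t\psi^{-1}]$ is conjugate to $g$, so $\mu_S(g')\neq0$.

Fix $K\in\cD$ and put $K^j=g'^jK$. Choose $L\in\cD$ separated from all the $K^j$, and such that the isotopy from $K$ to $gK$ is generic with respect to $L$. Let $O\subset U$ be the open set of points moved by some $\phi_t$. The isotopy $\psi\phi_t\psi^{-1}$ is stationary on $O$, so $\partial K^j$ and $\partial K$ coincide in $O$, together with their gradings.

Only points of $\partial K^j\cap O$ can be carried by $\phi_t$ into $\partial L$. So the isotopies from $K^j$ to $gK^j$ have the same crossings for all $j$, and they share one set $\Delta$. By \eqref{eq:estimate} and Lemma \ref{lem:window}, the sequence
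$$e(K^j,L)=b(K,L)-(n-1)\,d(g'^jK,L)$$
is bounded. Since $n\geq2$, this gives $\mu_S(g')=0$, a contradiction.
\end{proof}

\subsection{Surgery}

Let $W'$ be obtained from $W$ by attaching Weinstein handles along a closed region $A\subset V$, so that $V\setminus A$ is also an open subset of $V'=\partial W'$. Write $\mu'_S$ for the quasi-morphism defined by $S\subset W'$.

\begin{lemma}\label{lem:local}
Suppose that some $K\in\cD$ has its boundary in $V\setminus A$. Then $\mu'_S(\wt\phi_h)=\mu_S(\wt\phi_h)$ for every $h$ with compact support in $V\setminus A$.
\end{lemma}

\begin{proof}
Discs in $W$ with boundary in $V\setminus A$, and isotopies of such discs, are also discs and isotopies in $W'$. By (F4), their Floer groups with each other and with $S$ are the same in both domains. So the same is true of $d$. Apply the formula of Theorem \ref{thm:twist} to $K$ and a generic perturbation $L$ of $K$.
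\end{proof}

\begin{lemma}\label{lem:avoid}
Suppose $\mu_S\neq0$. Let $\Gamma\subset V$ be a closed isotropic submanifold which has dimension at most $n-2$, or is a loose Legendrian with $n\geq3$. Then there are $K\in\cD$ with $\partial K\cap\Gamma=\varnothing$, and $h$ compactly supported in $V\setminus\Gamma$, such that $\mu_S(\wt\phi_h)\neq0$.
\end{lemma}

\begin{proof}
It suffices to find an isotopy $K_t$ in $\cD$ whose boundary avoids $\Gamma$, and which satisfies $|d(K_1,L)-d(K_0,L)|>4$ for some $L$. We then extend $\partial K_t$ to a contact isotopy supported near its trace and apply \eqref{eq:estimate}.

In the first case, take the isotopy from $K$ to $gK$ for some $g$ with $\mu_S(g)>8$. The trace of its boundary has dimension $n$, and $n+(n-2)<\dim V$. Hence a small perturbation of the isotopy avoids $\Gamma$.

In the second case we use Liu's theorem \cite{Liu}, reproved in \cite{DRS}: a closed loose Legendrian lies in a positive loop $\Gamma_t$ which is contractible among Legendrian loops. Choose a contact isotopy $\phi_t$ with $\phi_t(\Gamma)=\Gamma_t$. Its Hamiltonian is prescribed only along $\Gamma_t$, where it is positive, so we may take it positive everywhere. By \eqref{eq:positive}, the element $g=[\phi_t]$ has $\mu_S(g)>0$.

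Parametric isotopy extension lifts the contraction of the loop $\Gamma_t$ to a homotopy of the path $\phi_t$ with fixed ends. Thus $g$ is represented by a path of contactomorphisms which all preserve $\Gamma$, and so is every power of $g$. Take $K\in\cD$ with $\partial K\cap\Gamma=\varnothing$, and take $k$ with $\mu_S(g^k)>8$. The path representing $g^k$ moves $\partial K$ within $V\setminus\Gamma$, which gives the required isotopy.
\end{proof}

Theorem \ref{thm:twist}(ii) follows. Apply Lemma \ref{lem:avoid} to the attaching sphere, take the handle thin enough to miss $\partial K$ and the support of $h$, and use Lemma \ref{lem:local}. This completes the proof of Theorem \ref{thm:twist}. Note that item (ii) includes boundary connected sums, since $W$ may be disconnected.

\subsection{Existence results}

\begin{prop}\label{prop:sphere}
For every $n\geq3$ there is an $(n-1)$-connected Weinstein domain $X$ of dimension $2n$ containing a Lagrangian sphere $S$ with $\mu_S\neq0$, such that $\partial X$ is $S^{2n-1}$ with a contact structure in the standard homotopy class.
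\end{prop}

\begin{proof}
Let $P$ be the plumbing of eight copies of $D^*S^n$ along the $E_8$ tree. Its intersection form is unimodular for both parities of $n$, so $\partial P$ is a homotopy sphere $\Sigma$. The domain $P$ is obtained from one copy of $D^*S^n$ by attaching seven handles of index $n$.

By \cite[Theorem 13.1]{CE}, the cobordism formed by these handles has a flexible Weinstein structure which agrees with the given one near its negative end. We thus get a Weinstein domain $P'$, diffeomorphic to $P$, which is built from $D^*S^n$ by attaching handles along loose Legendrian spheres, one at a time. Making a handle thinner changes neither the smooth type of the domain nor its contact boundary. So by Theorem \ref{thm:twist}(i) and (ii), we may assume that the zero section $S\subset P'$ has $\mu_S\neq0$.

Almost contact homotopy spheres of dimension $2n-1$ form a group under connected sum. Let $\Sigma'$ be the inverse of $\partial P'$ in this group. Bowden--Crowley--Stipsicz \cite[Theorem 1.2]{BCS} prove that an almost contact manifold of dimension at least five is Stein fillable if and only if its class in the bordism group of its complex normal type vanishes. For homotopy spheres of dimension $2n-1$ this group is $\Omega_{2n-1}(BU\langle n\rangle)$, and the class is additive under connected sum. It vanishes for $\partial P'$ and for the standard sphere, hence for $\Sigma'$.

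Let $P''$ be a Weinstein filling of $\Sigma'$. It is $(n-1)$-connected, being obtained from a homotopy sphere by attaching handles of index at least $n$. The boundary connected sum $X=P'\natural P''$ has the required boundary, and $\mu_S\neq0$ by Theorem \ref{thm:twist}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take copies $(X_i,S_i)$, $i=1,\dots,r$, of the pair from Proposition \ref{prop:sphere}, and choose points $x_i\in\partial X_i$. Lemma \ref{lem:avoid} gives a disc $K_i$ and an element $g_i$ supported in $\partial X_i\setminus\{x_i\}$, with $x_i\notin\partial K_i$ and $\mu_{S_i}(g_i)\neq0$. Join each $X_i$ to $W_0$ by a thin $1$-handle with one foot at $x_i$ and the other in a fixed ball of $Y$.

The boundary of the resulting domain $W$ is $Y$, with a contact structure $\xi$ which is homotopic to $\xi_0$ and equal to it outside the ball. Put $\mu_i=\mu_{S_i}$. Then $\mu_i(g_i)\neq0$ by Lemma \ref{lem:local}. For $j\neq i$ we have $\mu_j(g_i)=0$ by \eqref{eq:subheavy}, applied to $K_j$. Hence the $\mu_i$ are linearly independent.

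Since $H^2(X)=0$, the condition $2c_1(W_0)=0$ implies $2c_1(W)=0$. By Theorem \ref{thm:twist}(iii), the $\mu_i$ then have the vanishing property and agree on the central subgroup $\pi_1(\Cont_0(Y,\xi))$. So their differences descend.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The geodesic flow makes $S^*S^2=\R P^3$ a circle bundle of Euler number $-2$ over the sphere of oriented great circles. The boundary of a cotangent fiber $F$ sweeps out the preimage $Z$ of an equator. This is a pre-Lagrangian torus which splits $\R P^3$ into two solid tori. Cut off the Hamiltonian of the geodesic loop $\gamma$ outside a small neighborhood of $Z$. The resulting element $g$ satisfies $g^kF=\gamma^kF$ for all $k$, so $\mu_S(g)=2$ by \eqref{eq:geodesic}.

Take $r$ copies of these objects, indexed by $i$. Join the $i$-th copy of $D^*S^2$ to a filling of $Y$ by a $1$-handle with one foot in a solid torus $U_i$ bounded by $Z_i$. Let $\kappa_i$ be the connected sum, formed through this handle, of $k_i$ with the core of $U_i$. The link $\bigcup\kappa_i$ misses the tori $Z_j$.

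By Legendrian approximation and stabilization, we can attach Weinstein handles along the $\kappa_i$ with any sufficiently negative framings $-N_i$, away from the tori. Call the result $W$. If the $g_j$ are supported close enough to the $Z_j$, then Lemma \ref{lem:local} and \eqref{eq:subheavy} give $\mu_{S_i}(g_j)=2\delta_{ij}$.

Smoothly, $\R P^3$ is the $(-2)$-surgery on an unknot, and the core of $U_i$, being a fiber of the circle bundle, is a meridian of this unknot. So $\partial W$ is the surgery on the $k_i$ with coefficients $-N_i$ and on their meridians with coefficients $-2$. By the slam-dunk move, this is the surgery on the $k_i$ with coefficients $-N_i+\frac12$.

Finally let $Y=S^3$, filled by the ball. Then $W$ is simply connected, and $c_1(W)$ vanishes on the spheres $S_i$. Its values on the remaining generators of $H_2(W)$ are the rotation numbers of the $\kappa_i$. A stabilization raises $N_i$ by one and changes the rotation number by $\pm1$, with either sign available. So we can arrange $c_1(W)=0$ for all large $N_i$ of the appropriate parity, and Theorem \ref{thm:twist}(iii) applies.
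\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:descent}]
Let $W'=W\natural D^*T^n$, with the standard grading on the second summand. By Theorem \ref{thm:twist}, $\mu_S$ is nonzero for $W'$, and it suffices to prove that $m=0$ on $\pi_1(\Cont_0(\partial W'))$.

Let $N\subset D^*T^n$ be the conormal bundle of $T^{n-1}\times\{0\}$, and let $F$ be a fiber disjoint from it. For the flat metric, the Reeb trajectories through $\partial N$ fill two $n$-tori. Attach the $1$-handle away from these tori and from $\partial F$, and use a contact form which is the flat one near them. The Reeb chords from $\partial N$ to $\partial F$ then correspond to the infinitely many geodesics which leave $T^{n-1}$ orthogonally and end at the base point of $F$. All are nondegenerate of Morse index zero, so they have the same degree $j$.

The wrapped Floer complex is generated by intersection points and Reeb chords \cite{AS}. Therefore $HW^j(N,F)$ is infinite-dimensional. For a loop $\gamma$, the graded Lagrangian $\gamma N$ is isotopic to $N$, so $HW^j(\gamma N,F)$ is infinite-dimensional as well. Its complex is generated by finitely many intersection points and by the same chords, whose degrees have been shifted by $\pm m(\gamma)$. Hence $m(\gamma)=0$.
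\end{proof}

\subsection{Products}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $\mu$ be a monotone quasi-morphism of defect $D$. Let $\rho_i\colon\wh W_i\to[0,\infty)$ be the radial coordinate, homogeneous of degree one and extended by zero over the skeleton. The symplectization of $V$ is the set $\{\rho_1+\rho_2>0\}$, and contact Hamiltonians are the smooth functions on it which are homogeneous of degree one.

Choose a smooth compactly supported function $f\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$, and put
$$h_1=\rho_2\,f(\rho_1/\rho_2),\qquad h_2=\rho_1\,f(\rho_2/\rho_1).$$
These are smooth, and their sum is positive. They Poisson commute, since on a dense open set they are functions of the commuting pair $\rho_1,\rho_2$. Thus $\mu(\wt\phi_{h_1+h_2})=\mu(\wt\phi_{h_1})+\mu(\wt\phi_{h_2})$. By \eqref{eq:positive} and symmetry, it is enough to show that $\mu(\wt\phi_{h_1})=0$.

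The hypersurface $\{\rho_2=1\}=\wh W_1\times\partial W_2$ is an open subset of $V$, with contact form $\lambda_1+\lambda_2$. A compactly supported Hamiltonian $F$ on $\wh W_1$ can be regarded as a contact Hamiltonian on this subset, and extended by zero. Its contact flow is the Hamiltonian flow of $F$ on the first factor, combined with the Reeb flow on the second factor for the time given by the action. This defines a homomorphism $\wt\Ham_c(\wh W_1)\to\wt\Cont_0(V)$.

The pullback of $\mu$ under this homomorphism is a quasi-morphism of defect at most $D$. Write $\nu(F)$ for its value on the time-one flow of $F$. Then $\nu$ is monotone in $F$. Moreover,
$$0\leq\nu(F)\leq c\max F\qquad\text{for }F\geq0,$$
where $c=\mu(\wt\phi_{h_0})$ for a fixed positive contact Hamiltonian $h_0\geq\rho_2$.

The function $h_1$ corresponds to $F=f(\rho_1)$. Fix $\epsilon>0$. Since $\wh W_1$ has infinite volume, there is a compactly supported function $B$ with $0\leq B\leq\epsilon$, whose support is disjoint from that of $F$, and whose integral equals that of $F$. The flow of $F-B$ has zero Calabi invariant. By Banyaga's theorem \cite{Ban}, it is a product of some number $N$ of commutators in $\wt\Ham_c(\wh W_1)$.

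Let $\psi_s$ be the Liouville flow, parametrized so that $\psi_s^*\lambda_1=s\lambda_1$. Conjugation by $\psi_s$ is an automorphism of $\wt\Ham_c(\wh W_1)$. It takes the flow of $H$ to the flow of $H_s=sH\circ\psi_s^{-1}$. So the flow of $(F-B)_s$ is a product of $N$ commutators for every $s$.

For large integers $s$ we have $F_s=sf(\rho_1/s)\geq sF$. The flows of $(F-B)_s$ and $B_s$ commute, and therefore
$$s\,\nu(F)\leq\nu(F_s)=\nu\big((F-B)_s\big)+\nu(B_s)\leq2ND+cs\epsilon.$$
Letting $s\to\infty$ gives $\nu(F)\leq c\epsilon$. As $\epsilon$ was arbitrary, $\nu(F)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
The standard structure is non-orderable \cite{EKP}, and Proposition \ref{prop:sphere} gives a structure of the third kind.

For the second kind, let $M$ be Ramanujam's surface. It is a contractible affine surface with nonzero symplectic cohomology \cite{SS,Sei08}. The product $M^{n/2}$ is the completion of a Stein domain diffeomorphic to a ball, so its boundary is $S^{2n-1}$ in the standard homotopy class. Its symplectic cohomology is nonzero by the K\"unneth formula \cite{Oan}, and hence the boundary is orderable \cite{CCD}. By Theorem \ref{thm:product} it carries no monotone quasi-morphism.
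\end{proof}

\subsection{Rigidity results}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $\mu$ be a nonzero monotone quasi-morphism. Following \cite{BZ}, call a closed set $Q\subset V$ \emph{subheavy} if $\mu(\wt\phi_h)=0$ for all autonomous $h$ vanishing on $Q$, and \emph{superheavy} if $\mu(\wt\phi_h)>0$ for all autonomous $h$ positive on $Q$. By \cite[Proposition 1.10, Theorem 1.11, Proposition 1.13]{BZ}, both properties are invariant under $\Cont_0(V)$ and pass to larger closed sets, a subheavy set invariant under a Reeb flow is superheavy, and every subheavy set meets every superheavy set.

By \eqref{eq:subheavy}, the Legendrians $\partial K$ and $\partial L$ are subheavy for $\mu_S$. So a closed Reeb-invariant set containing $\partial L$ is superheavy, and it meets every image of $\partial K$ under $\Cont_0(V)$.

In the proof of Theorem \ref{thm:three}, the torus $Z_i$ contains $\partial F_i$. It is invariant under the Reeb flow of any contact form which is standard near it. Hence $\partial F_i$ cannot be displaced from $Z_i$, and in particular $Z_i$ is not displaceable. The torus $Z_i$ is compressible, because the solid torus on the side opposite to $U_i$ is untouched by the surgeries.
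\end{proof}

\end{document}
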